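# Counting and sampling up to the Lovász Local Lemma threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** Counting and sampling the solutions of a general constraint satisfaction problem is tractable for $pD^2\lesssim1$ and hard beyond that scale, although solutions exist for $ep(D+1)\le1$. We show that this gap closes when constraints have small overlaps. For arbitrary predicates with small overlaps, we give polynomial-time algorithms under $pD^{1+o(1)}\le1$. For $k$-CNF formulas in which two clauses share at most one variable, we prove a sharp computational phase transition at variable degree $(1+o(1))2^k/(ek)$. This is the local lemma bound, including its constant.

## 1. Introduction

Consider a constraint satisfaction problem (CSP) on $n$ variables with domains of size at most $q$. Each constraint involves at most $k$ variables, shares variables with at most $D$ other constraints, and is violated by a uniform assignment with probability at most $p$. If $ep(D+1)\le1$, a solution exists [EL] and can be found efficiently [MT].

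Following Moitra [M], Jain, Pham and Vuong [JPV] asked whether solutions can be counted and sampled under similar conditions. They did so for $q^3kpD^7\le c$. After further progress [HWY, WY], Liu, Wang, Yin, Zhang and Zhou [LWYZZ] reached $4ep(D+1)^2\le1$; see also [A, JMP]. The exponent 2 is optimal in general [BGGGS].

In the hard instances, however, constraints share half of their variables. Qiu and Wang [QW] suggested that for bounded overlaps the tractable regime might extend to $pD\lesssim1$.

Call an instance *linear* if any two constraints share at most one variable. Its *degree* $d$ is the maximum number of constraints containing a variable. The best previous results for linear instances that I know are as follows.

- **$k$-CNF formulas.** Algorithms were known for $d\lesssim2^{k/2}/k$ [LWYZZ], and hardness for $d>5\cdot2^{k-1}$ [QW].
- **Monotone $k$-CNF formulas.** Randomized algorithms were known for $d\le c2^k/k^2$ [HSZ].
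- **Hypergraph $q$-colourings.** Algorithms were known for $d\le q^{k/2-o(k)}$ [FGW, LWYZZ], and hardness for $d\ge2kq^k\log q+2q$ [GGW]. The order $q^{k-1}$ was reached when $q=\Omega(\log n)$ [FA].

For *random* $k$-CNF formulas, density $2^k/\mathrm{poly}(k)$ is tractable [CLWYY].

### Results

Call a class of instances with fixed $k,q,D$ **tractable** if both of the following can be done in time $(n/\delta)^{O(1)}$:

- deterministically approximating the number of solutions within a factor $1\pm\delta$;
- sampling within total variation distance $\delta$ of a uniform solution.

As in [JPV], the exponent may depend on the fixed parameters.

**Theorem 1 (sharp threshold).** For every $\varepsilon\in(0,1)$ and every $k\ge k_0(\varepsilon)$:

(a) Linear $k$-CNF formulas of degree at most $(1-\varepsilon)2^k/(ek)$ are tractable.

(b) For linear $k$-CNF formulas of degree at most $\lceil(1+\varepsilon)2^k/(ek)\rceil$, approximating the number of solutions within any constant factor is NP-hard. There is no polynomial-time sampler with error $1/3$ unless NP = RP.

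**Theorem 2 (arbitrary predicates).** Let $\varepsilon\in(0,1)$, $L=\lceil50/\varepsilon^2\rceil$ and $D\ge\max(k,D_0(\varepsilon))$. Consider the CSPs in which each constraint is violated with probability at most $D^{-1-\varepsilon}$, even after the variables of any $L$ or fewer other constraints are fixed arbitrarily. This class is tractable.

If any two constraints share at most $r$ variables, such conditioning raises a violation probability by a factor of at most $q^{rL}$. This gives the following.

**Corollary 3.** With $\varepsilon,L,D$ as above, CSPs with overlaps at most $r$ are tractable when $q^{rL}pD^{1+\varepsilon}\le1$. In particular, as $k\to\infty$ with $r=o(k)$:

- $k$-CNF formulas are tractable for $d\le2^{(1-o(1))k}$;
- $q$-colourings of $k$-uniform hypergraphs are tractable for $d\le q^{(1-o(1))k}$.

Both exponents are twice the previous ones, and both are optimal by the hardness results above. Theorem 1(a) also gains a factor of order $k$ in the monotone case, whose exact threshold remains open.

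### Method

Small overlaps make expansions converge only up to a bounded size. Beyond that size a cluster can become dense, and the expansion diverges. Section 3 shows that a sufficiently accurate expansion of *bounded* size is enough.

We isolate an event by deleting the constraints at distance $R$ from it, one at a time. Each deletion is expanded until the expansion approaches the event or becomes too large. The leftover terms are absorbed into the event, and we repeat. An exponential potential shows that this recursion contracts, however large or dense the event becomes. Sections 4 and 5 construct the bounded expansions, and Section 6 proves hardness.

Deleting constraints rather than fixing variables follows [WY, LWYZZ]. The conversion of a flow into a sampler follows [A]. The flip identity in Section 5 is of Kirkwood–Salsburg type, and the separate treatment of nearly violated clauses goes back to Beck [B].

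## 2. Preliminaries

Let $F$ be the set of constraints and $V$ the set of variables. We also write $c$ for the nonempty variable set of a constraint $c$, and $1_c$ for the indicator that $c$ is violated. Let $P$ be the uniform measure on assignments. For $G\subseteq F$, let $Z(G)$ be the number of assignments satisfying $G$, and let $\mu_G$ be the uniform measure on them.

Write $u\sim v$ if $u\ne v$ lie in a common constraint of $F$. All distances refer to this graph.

An *event* is a $\{0,1\}$-valued function $g$ with a declared set $\operatorname{supp}g$ of variables that determine it. We use the following form of the local lemma [EL; HSS, Theorem 2.1].

> If $x\in(0,1)$ and $p\le x(1-x)^D$, then $Z(G)>0$ and $\mu_G(g)\le P(g)(1-x)^{-N(g)}$ for all $G\subseteq F$, where $N(g)$ is the number of constraints of $F$ meeting $\operatorname{supp}g$.

Denote this upper bound by $\|g\|$. In Section 5 we replace $N(g)$ by the larger number $d\,|\operatorname{supp}g|$. In both cases
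$$\mu_G(g)\le\|g\|,\qquad \|gh\|\le\|g\|\,\|h\|\quad\text{for disjoint supports}.$$
We always choose $x$ rational, and we always have $\|1_c\|\le1/2$.

**Moves.** A *move* is a signed measure $\nu-\iota_*\nu$, where $\nu=g\mu_H$ for an event $g$ and some $H\subseteq F$, and $\iota$ is an involution of the set of assignments. All our events and involutions can be evaluated in polynomial time.

A move *avoids* $A\subseteq V$ if $\iota$ never changes a variable of $A$. Write $\nu\equiv_A\nu'$ if $\nu-\nu'$ is a linear combination of moves avoiding $A$. Write $\equiv$ for $\equiv_\emptyset$.

- **(M1)** Equivalent measures have the same total mass.
- **(M2)** If $\nu\equiv_A\nu'$ and $f$ is an event supported in $A$, then $f\nu\equiv f\nu'$. This holds because $f\circ\iota=f$.
- **(M3)** Suppose $\operatorname{supp}g\subseteq U$, and every constraint of $H$ is inside $U$ or disjoint from it. Then $g\mu_H\equiv_{V\setminus U}\mu_H(g)\mu_H$.

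For (M3), let $S$ be the set of assignments to $U$ satisfying the constraints of $H$ inside $U$. The difference of the two sides is $|S|^{-1}\sum_{\sigma,\tau\in S}g(\sigma)(1_\sigma\mu_H-1_\tau\mu_H)$, and each bracket is a move.

**Deletion identities.** Put
$$\langle H,g\rangle=(g-\mu_H(g))\mu_H,\qquad \kappa(H,c)=\frac1{1-\mu_H(1_c)}.$$
Since $\mu_{H+c}=\kappa(H,c)(1-1_c)\mu_H$, we have
$$\Delta(G,b):=\mu_G-\mu_{G+b}=\kappa(G,b)\langle G,1_b\rangle,\tag{1}$$
$$\langle H+c,g\rangle=\kappa(H,c)\big[\langle H,g\rangle-\langle H,g1_c\rangle+\mu_{H+c}(g)\langle H,1_c\rangle\big].\tag{2}$$
To check (2), note that the two sides differ by a multiple of $\mu_H$, and both have total mass zero.

## 3. From bounded expansions to algorithms

Fix an integer $s\ge k$. A *monomial* $a$ is a rational number times a formal product of factors of two kinds: $\mu_H(g)$ with $|\operatorname{supp}g|\le s$, and $\kappa(H,c)$. Its *bound* $\bar a\ge|a|$ is obtained by taking the absolute value of the rational number and replacing these factors by $\|g\|$ and $(1-\|1_c\|)^{-1}$.

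The *weight* of a term $a\,g\mu_H$ or $a\langle H,g\rangle$ is $\bar a\|g\|$. Writing $a\langle H,g\rangle=a\,g\mu_H-a\mu_H(g)\mu_H$ doubles the total weight.

**Definition.** A class of instances is *locally expandable* if there are constants $R\ge2$, $s$, $\zeta$, $\eta$, and for each instance a function $M:F\times V\to[0,\infty)$, with the following properties.

**(E1)** Let $G\subseteq F$, $b\in F\setminus G$ and $A\subseteq V$ with $\operatorname{dist}(b,A)\ge R$, where $A$ may be empty. In polynomial time one can write down an identity
$$\Delta(G,b)\equiv_A\sum_j a_j\,h_j\mu_{G_j}.$$
Here $G_j\subseteq G$, $|G\setminus G_j|\le s$, and $h_j$ is an event whose support has size at most $s$ and is disjoint from $A$. The identity uses $O(1)$ terms and moves. Their coefficients are monomials with at most $s$ factors and rational parts of $O(1)$ bits.

**(E2)** $\sum_j\bar a_j\|h_j\|\le\zeta+\sum_{v\in A}M(b,v)$.

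**(E3)** For every $v$, we have $\sum_{b:\operatorname{dist}(b,v)\ge R}M(b,v)\le\eta$. Moreover,
$$100s^2(\eta+\zeta B)\le1,\qquad\text{where }B=(D+1)^{R+1}.$$

Note that at most $B$ constraints lie within distance $R$ of any variable.

**Theorem 4.** Every locally expandable class is tractable.

### 3.1 A contracting recursion

Let $f$ be an event with support $A$, of any size. Let $b_1,\dots,b_m$ be the constraints of $G$ at distance exactly $R$ from $A$. Call them the *boundary* of $(G,f)$. Put $G_i=G\setminus\{b_1,\dots,b_i\}$, so that
$$\mu_G=\mu_{G_m}-\sum_{i=1}^m\Delta(G_i,b_i).$$
No constraint of $G_m$ crosses the ball of radius $R$ around $A$. Hence $\mu_{G_m}(f)$ can be computed exactly by enumerating $e^{O(|A|)}$ assignments. By (E1), (M2) and (M3),
$$f\mu_G\equiv\mu_{G_m}(f)\,\mu_{G_m}-\sum_{i,j}a_{ij}\,fh_{ij}\,\mu_{G_{ij}},\qquad G_{ij}\subseteq G_i.\tag{3}$$

Define
$$w(b,v)=M(b,v)\mathbf 1[\operatorname{dist}(b,v)\ge R]+\zeta\,\mathbf 1[\operatorname{dist}(b,v)=R],$$
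$$\Pi(G,f)=\|f\|\exp\Big(\theta\sum_{b\in G}\sum_{v\in\operatorname{supp}f}w(b,v)\Big),\qquad\theta=100s.$$
By (E3), any $s$ variables contribute at most 1 to the exponent. In particular, $\Pi(G,g)\le e\|g\|$ when $|\operatorname{supp}g|\le s$.

**Lemma 5.** In (3), $\displaystyle\sum_{i,j}\bar a_{ij}\Pi(G_{ij},fh_{ij})\le\frac e{100s}\Pi(G,f)$.

*Proof.* Put $w_i=\sum_{v\in A}w(b_i,v)$. By (E2), $\sum_j\bar a_{ij}\|h_{ij}\|\le w_i$. The constraints $b_1,\dots,b_i$ are absent from $G_{ij}$, so
$$\Pi(G_{ij},fh_{ij})\le e\|h_{ij}\|\,e^{-\theta(w_1+\dots+w_i)}\,\Pi(G,f).$$
Finally, $\sum_iw_ie^{-\theta(w_1+\dots+w_i)}\le\int_0^\infty e^{-\theta y}\,dy=1/\theta$. ∎

### 3.2 Counting

Taking total masses in (3) gives
$$\mu_G(f)=\mu_{G_m}(f)-\sum_{i,j}a_{ij}\mu_{G_{ij}}(fh_{ij}).$$
Set $E_0(G,f)=0$. Define $E_{t+1}(G,f)$ by evaluating the right side as follows. Compute the first term exactly. Use $E_t$ for every other probability, including those inside $a_{ij}$. Then clip the result to $[0,\|f\|]$.

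We claim that
$$|E_t(G,f)-\mu_G(f)|\le2^{-t}\Pi(G,f).$$
This is clear for $t=0$. Suppose it holds for $t$. Then each factor of $a_{ij}$ has error at most $e2^{-t}$ times its bound; for $\kappa$ this uses $\|1_c\|\le1/2$. Term $(i,j)$ therefore has error at most $(es+1)2^{-t}\bar a_{ij}\Pi(G_{ij},fh_{ij})$. Lemma 5 completes the induction.

For the running time, the boundary of $(G_{ij},fh_{ij})$ has at most $m-i+sB$ constraints. A call made for a factor has at most $sB$ boundary constraints. Let $N$ bound the number of terms in (E1), and put $\Lambda=1+N(s+1)2^{sB}$. Induction shows that $E_t$ makes at most $2^m\Lambda^t$ calls.

Starting from support size at most $s$, all supports have size $O(t)$. So the running time, including rational arithmetic, is $e^{O(t)}\mathrm{poly}(n)$.

Order $F=\{c_1,c_2,\dots\}$ and put $F_i=\{c_1,\dots,c_i\}$. Then
$$Z(F)=Z(\emptyset)\prod_i\big(1-\mu_{F_{i-1}}(1_{c_i})\big),$$
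and every factor in the product is at least $1/2$. Taking $t=O(\log(n/\delta))$ gives the counting algorithm. It also approximates $Z(H)$ for every $H\subseteq F$.

### 3.3 Sampling

**Claim.** For every $T\ge0$, each $\Delta(G,b)$ is an explicit combination of $e^{O(T)}$ moves, up to an error of $\ell_1$-norm at most $2\cdot4^{-T}$. The coefficients are monomials with $O(T)$ factors and rational parts of $O(T)$ bits.

*Proof.* Apply (E1) with $A=\emptyset$, and call the resulting terms generation 0. Applying (3) to a term of generation $t$ produces one term $a\mu_H$, together with terms of generation $t+1$. Do this for all $t<T$.

By Lemma 5, the sum of $\bar a\,\Pi$ over generation $t$ is at most $e\zeta(e/100)^t$. In particular, generation $T$ has $\ell_1$-norm at most $16^{-T}/2$.

Since $\Delta(G,b)$ has mass zero, the coefficients of the terms $a\mu_H$ have a sum of absolute value at most $16^{-T}/2$. So we may discard generation $T$ and replace each $\mu_H$ by $\mu_H-\mu_G$, at a total cost of $16^{-T}$.

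For a term arising from generation $t$, we have $H\subseteq G$ and $|G\setminus H|\le2sB(t+1)$. Thus $\mu_H-\mu_G$ telescopes into at most that many measures $\Delta(\cdot,\cdot)$. By (E3), the absolute coefficients of all such measures from generation $t$ sum to at most
$$2sB(t+1)\,e\zeta(e/100)^t\le(2e/100)^{t+1}\le16^{-(t+1)}.$$

Apply the claim to each of them inductively, with $T-t-1$ in place of $T$. The case $T=0$ is trivial. The total error is at most
$$16^{-T}+\sum_{t<T}16^{-(t+1)}\cdot2\cdot4^{-(T-t-1)}\le2\cdot4^{-T}.$$

By the call count in §3.2, we can enlarge $\Lambda$ so that generation $t$ produces at most $\Lambda^{t+1}$ measures $\Delta$, and the generations below $T$ use at most $\Lambda^T$ moves. Induction then bounds the total number of moves by $(3\Lambda)^T$. ∎

Now $P-\mu_F=\sum_i\Delta(F_{i-1},c_i)$. Apply the claim with $T=O(\log(n/\delta))$. Use §3.2 to approximate all coefficients and all normalizations $Z(H)$ to sufficient inverse-polynomial accuracy.

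View $a(\nu-\iota_*\nu)$ as a flow of size $|a|\nu(\sigma)$ from each $\sigma$ to $\iota\sigma$, reversed if $a<0$. Summing these gives a nonnegative flow $J$ on assignments with
$$\|P-\hat\mu-\mathrm{out}+\mathrm{in}\|_1\le\delta.$$
Here $\mathrm{out}$ and $\mathrm{in}$ are the outflow and inflow of $J$, and $\hat\mu\le(1+\delta)\mu_F$ is a computable multiple of $\mu_F$. The total flow is polynomial, and the arcs at any assignment can be listed in polynomial time.

Put $Q=\max(\hat\mu+\mathrm{out},\,P+\mathrm{in})$ pointwise. Start a walk from $P$. At $\sigma$, output $\sigma$ with probability $\hat\mu(\sigma)/Q(\sigma)$, move to $\tau$ with probability $J(\sigma,\tau)/Q(\sigma)$, and otherwise fail.

Since $P+\mathrm{in}\le Q$, induction on time shows that the expected number of visits to $\sigma$ is at most $Q(\sigma)$. Therefore:

- the expected length of the walk is polynomial;
- the walk fails with probability at most $\delta$;
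- it outputs $\sigma$ with probability at most $(1+\delta)\mu_F(\sigma)$.

Truncating the walk by Markov's inequality gives a sampler with error $O(\delta)$. This proves Theorem 4. ∎

## 4. Proof of Theorem 2

Put $\rho=D^{-1-\varepsilon}$ and $x=1/(10(L+1)(D+1))$. For large $D$ the local lemma applies. For a set $\Gamma$ of at most $L+1$ constraints, let $g_\Gamma=\prod_{c\in\Gamma}1_c$. The hypothesis gives $\|g_\Gamma\|\le2\rho^{|\Gamma|}$. So the *nominal weight* $2\bar a\rho^{|\Gamma|}$ of $a\langle H,g_\Gamma\rangle$ bounds its weight.

Start from (1), whose nominal weight is at most 1. One *round* acts on a term $a\langle H,g_\Gamma\rangle$ with $|\Gamma|\le L$ and $\Gamma\cap H=\emptyset$. It uses (2) to delete the at most $LD$ constraints of $H$ meeting $\operatorname{supp}g_\Gamma$, always continuing with the first term of (2). The last such term is equivalent to zero by (M3).

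The bounds of the factors $\kappa$ in a round have product at most 2. So each deleted constraint $c$ leaves two terms, with events $g_{\Gamma+c}$ and $1_c$, whose nominal weights total at most $6\rho$ times that of the parent.

After $\ell$ rounds, the terms are indexed by sequences $b=c_0,c_1,\dots,c_\ell$ of distinct constraints, in which each $c_i$ with $i\ge1$ meets an earlier one. Each sequence carries weight at most $(6\rho)^\ell$. Stop when $\ell=L$ or $\operatorname{dist}(c_\ell,A)\le1$. Then all supports are disjoint from $A$, and all moves avoid $A$. So (E1) holds with $s=D^2$.

If either $c_0$ or $c_\ell$ is prescribed, there are at most $(LD)^\ell$ sequences. Indeed, choose an earlier neighbour for each index, and embed the resulting tree starting from the prescribed constraint. Put $\gamma=6\rho LD\le D^{-\varepsilon/2}$.

Then (E2) holds with $\zeta=2\gamma^L$, where $M(b,v)$ is the sum of $2(6\rho)^\ell$ over all such sequences in $F$ with $c_0=b$, $\ell\le L$ and $\operatorname{dist}(c_\ell,v)\le1$. These sequences satisfy $\ell\ge\operatorname{dist}(b,v)-1$. So we may take $\eta=4(D+1)^2\gamma^{R-1}$.

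With $R=\lceil14/\varepsilon\rceil+1$, we get $s^2\eta=O(D^{-1})$ and $s^2\zeta B=O_\varepsilon(D^{4+17/\varepsilon-25/\varepsilon})=o(1)$. Thus (E3) holds for large $D$, and Theorem 4 applies. ∎

## 5. Proof of Theorem 1(a)

In this section, asymptotic notation refers to $k\to\infty$ with $\varepsilon$ fixed. Put
$$p=2^{-k},\quad d=\Big\lfloor\frac{(1-\varepsilon)2^k}{ek}\Big\rfloor,\quad D=kd-1,\quad x=\frac1{kd},\quad\beta=(1-x)^{-d}.$$
Since $(1-x)^{kd-1}\ge1/e$, the local lemma applies, and $e^{1/k}\le\beta\le e^{1/(k-1)}$. Also put
$$m=k^5,\qquad t=\lfloor k^{1/3}\rfloor.$$

A *cylinder* $C$ is a partial assignment, and its variables are its *pins*. We also use $C$ for its indicator and for its set of pins. Thus $\|C\|=(\beta/2)^{|C|}$.

A term $a\langle H,C\rangle$ is *clean* if no clause of $H$ contains two pins. By linearity, $\langle H,1_c\rangle$ is clean whenever $c\notin H$. Fix orders on the variables and on the clauses.

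### 5.1 One round

A round acts on a clean term $a\langle H,C\rangle$ with $1\le|C|\le m$. It consists of a flip followed by repairs.

**Flip.** Let $u$ be the first pin, and let $C^-$ be $C$ with $u$ unpinned. Let $\xi=1$ if the value of $u$ agrees with $C$, and $\xi=-1$ otherwise. Then $C=\frac12C^-(1+\xi)$.

For $c\in H$ containing $u$, let $\chi_c$ indicate that the other $k-1$ literals of $c$ are false. Then $\xi C^-\prod_c(1-\chi_c)\mu_H$ is a move, whose involution flips $u$.

Expand $1-\prod_c(1-\chi_c)$ by inclusion–exclusion. On solutions of $H$, the event $\chi_c$ forces $u$ to satisfy $c$. After centring by (M1), we obtain
$$\langle H,C\rangle\equiv_{V\setminus\{u\}}\tfrac12\langle H,C^-\rangle+\tfrac12\sum_{K\ne\emptyset}\pm\langle H,C_K\rangle.\tag{4}$$
Here $K$ ranges over sets of clauses of $H$ that all contain $u$ with the same sign. The cylinder $C_K$ extends $C^-$ by making this literal of $u$ true and all other literals of these clauses false. By cleanness and linearity, $|C_K|=|C|+(k-1)|K|$. Put $C_\emptyset=C$.

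**Repair.** The first term of (4) is clean. In every other term, while the current formula has a clause with at least two pins, treat the first such clause $c$ as follows.

- If the pins satisfy $c$, or $c$ has more than $t$ unpinned variables, delete $c$ using (2). We call the three resulting terms the *skip*, the *violation* and the *restart*. The violation vanishes if the pins satisfy $c$; otherwise it pins the remaining literals of $c$ to false. The restart is clean, so it ends the round on its branch.
- Otherwise, *split* $c$: write the term as a sum over all assignments to the unpinned variables of $c$ that satisfy $c$.

A branch stops if it has more than $m$ pins or has made $k^3$ splits. We also allow branches to be stopped arbitrarily at any time after the flip.

A branch that undergoes repair never has more than $2m$ pins. By linearity, it treats at most $2m^2$ clauses, each at most twice.

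### 5.2 A round contracts

Call $\omega:V\to[0,\infty)$ *admissible* if
$$ep\sum_{v\sim y}\omega(v)\le(1-\varepsilon/2)\,\omega(y)\qquad\text{for all }y\in V.\tag{5}$$
Write $\omega(S)=\sum_{v\in S}\omega(v)$. Put $\alpha=\beta e^{1/k^2}/2$ and $z=\alpha^{k-1}$. Then
$$e^{1/k}\le2\alpha\le e^{2/k},\qquad z\le2ep\,e^{1/k},\qquad\alpha^k\le3p.$$
Define the *load* of $a\langle H,C\rangle$ as $\bar a\alpha^{|C|}$. This is its weight times $e^{|C|/k^2}$. Its *potential* is its load times $\omega(C)$.

**Lemma 6.** For admissible $\omega$, the final terms of a round have total potential at most $1-\varepsilon/(2k)$ times the initial potential. The final terms with $k^3$ splits have total potential at most $2^{-k^{5/2}/10}$ times the initial potential.

*Proof.* Normalize the initial load to 1, and put $\Omega=\omega(C)$. The terms in (4) have loads $1/(2\alpha)$ and $z^{|K|}/2$.

Along a branch, the factors $\kappa$ contribute $1+O(pm^2)$ in total. Apart from these factors:

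- a skip preserves the load;
- a violation or split multiplies it by $\alpha$ per new pin;
- a restart multiplies it by at most $3p$.

**Step 1: main terms.** Call a final term *main* if it involves no violation, split or restart. There is at most one for each $K$. Since $dz/2\le(1-\varepsilon)e^{1/k}/k$, condition (5) gives
$$\begin{aligned}\tfrac12\sum_{K\neq\emptyset}z^{|K|}\omega(C_K)&\le\tfrac12\big((1+z)^d-1\big)\Omega+\tfrac12z(1+z)^{d-1}\sum_{v\sim u}\omega(v)\\&\le\Big(\frac{1-\varepsilon}k+O(k^{-2})\Big)\Omega+(1-\varepsilon/3)\,\omega(u).\end{aligned}$$
The first term of (4) has potential at most $e^{-1/k}(\Omega-\omega(u))$. So the main terms contribute at most
$$\big(1-\varepsilon/k+O(k^{-2})\big)\Omega.\tag{6}$$
We also record that, including $K=\emptyset$,
$$\sum_Kz^{|K|}\omega(C_K)=O(\Omega).\tag{7}$$

**Step 2: encoding a branch.** Consider any intermediate or final term that descends from some $C_K$ with $K\neq\emptyset$, has at most $2m$ pins, and is not a restart. Imagine the clauses of $K$ being pinned one at a time, in order.

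A clause of $H$ becomes *listed* once it has two pins. Number the listed clauses in order of listing, breaking ties by the fixed order. There are at most $2m^2$ of them.

A clause of $K$ is *special* if, when its turn comes, one of its variables other than $u$ lies in a listed clause. Let $K_0$ consist of the other clauses of $K$, and let $U$ be the set of pins of $C_{K_0}$.

By linearity, acting on one clause adds at most one pin to any other clause. Also, a clause of $K_0$ adds no pin to a listed clause. Hence:

$(*)$ For $c\in H\setminus K$, any variables of $c$ in $U$ are among its first two pins.

Call a clause *rare* if it is special, violated or split. Define its *core* as follows.

- For a special clause $c$, the core is $c\setminus\{u\}$.
- For a violated clause, it is all its variables except its first two pins.
- For a split clause, it is its pins just before the split, except the first two.

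Each core has at least $k-t-2$ variables and is disjoint from $U$. The literals of a rare clause on its core are false.

Call a pin *forced* if a special clause or a violation created it. Every other pin outside $U$ is a *split pin*.

Build a set $\mathcal W$, starting with the forced pins. While some rare clause has at least $t$ core variables outside $\mathcal W$, *mark* the first such clause and add its core to $\mathcal W$. Special clauses are never marked. Put $W=|\mathcal W|$. Then:

1. Each rare clause has at least $k-2t-2$ variables in $\mathcal W$. Counting pairs of variables and using linearity, there are at most $2W^2/k^2$ rare clauses. If there is any, then $W\ge k/2$.
2. The numbers of special, violated and marked clauses sum to at most $W/t$.
3. The number of split pins is at most $t\min(k^3,2W^2/k^2)\le t\sqrt{2k}\,W$.

We claim that, for each given $W\ge k/2$,
$$\sum_{\text{terms with this }W}\text{load}\cdot\omega(U)\le2^{-0.96W}\,\Omega.\tag{8}$$

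Let $j$ be the number of split pins outside $\mathcal W$. The load of the term is at most $z^{|K_0|}\alpha^{W+j}$. By item 3 and $2\alpha\le e^{2/k}$, this is at most $z^{|K_0|}2^{-W-j+o(W)}$.

Give the term a *code* consisting of:

- for each special clause, the number of a previously listed clause that it meets outside $u$, and the position of the shared variable in that clause;
- the list numbers of the violated clauses, and those of the marked clauses;
- the number of repair steps.

By item 2, there are $k^{O(W/t)}=2^{o(W)}$ codes.

Fix the code and $K_0$, and replay the branch. We recover $K$ in order, because a special clause is the unique clause through $u$ and its named variable. The code also decides between skips and violations. So only the values of the split pins remain to be chosen.

A split pin belongs to $\mathcal W$ exactly when it lies in an already listed marked clause other than the clause being split. The replay recognizes this. The value of such a pin is determined, since its literal in the marked clause is false.

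Each other split pin has at most two possible values. So the sum of $2^{-j}$ over all terms with this code and this $K_0$ is at most 1. Summing over the codes, and over $K_0$ by (7), proves (8).

**Step 3: at least two active clauses.** The *active* clauses of a final term are its rare clauses and, counted separately, its restart clause if it has one. A restart inherits $U$ and $W$ from its parent. Put $W^+=W+k$ for a restart, and $W^+=W$ otherwise.

Consider a non-main final term with at least two active clauses. At least one is rare, so $W\ge k/2$. Give each active clause $c$ the *level* $1+\operatorname{dist}(c,U)$, and let $\ell$ be the largest level.

By (5), $\omega$ grows by a factor of at most $2^k$ along an edge. So the pins of the term have total $\omega$-value at most $2m\,2^{k\ell}\omega(U)$.

For each $1\le i<\ell$, there are two rare clauses of level $i$. To see this, take the first active clause, in time, of level greater than $i$. It is disjoint from $U$, so its first two pins were created by two distinct earlier rare clauses. Their levels are at most $i$ by our choice, and at least $i$ because they meet it.

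Select two rare clauses at each level below $\ell$, and one active clause at level $\ell$. If $\ell=1$, select two active clauses instead. We have selected $\max(2,2\ell-1)\ge3\ell/2$ clauses.

Clauses whose levels differ by at least 2 are disjoint. So each selected rare clause shares at most five variables with the other selected rare clauses. By item 1,
$$W^+\ge\tfrac32\ell\,(k-2t-7),\qquad\text{and hence}\qquad k\ell\le0.7\,W^+.$$

Each term has at most one restart child, whose relative load is at most $4\cdot2^{-k}$. By (8), the terms under consideration with a given $W$ have total potential at most
$$2m\,\big(1+4\cdot2^{-0.3k}\big)\,2^{0.7W-0.96W}\,\Omega\le2^{-W/4}\,\Omega.$$
Summing over $W\ge k/2$ gives $O(2^{-k/8})\Omega$.

A term with $k^3$ splits has $W\ge k^{5/2}/\sqrt2$ by item 1. This proves the second assertion of the lemma.

**Step 4: exactly one active clause.** Let a non-main final term have just one active clause $c$. Then $K=K_0$, and the pins just before $c$ is treated are those of $C_K$.

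If $c\in K$, then $c$ is satisfied, and the term is a restart. Otherwise $c$ has exactly two pins by $(*)$, so it is violated or restarted. Thus each pair $(K,c)$ gives at most two final terms. They have load $O(p)z^{|K|}$, and their pins lie in $C_K\cup c$.

By (7), the pins in $C_K$ contribute $O(pm^2)\Omega$ to the total potential.

It remains to bound the contribution of $\omega(c)$ for $c\notin K$. By cleanness, one pin of $c$ lies in $c'\setminus\{u\}$ for some $c'\in K$. By linearity, the other lies in $C_{K'}$, where $K'=K\setminus\{c'\}$. Given $K'$ and $c$, there are at most $k$ choices for $c'$.

By (5), every variable $y$ satisfies $\sum_{c\ni y}\omega(c)\le\omega(y)/p$. So this contribution is at most
$$O(p)\cdot kz\sum_{K'}z^{|K'|}\,\omega(C_{K'})/p=O(kp)\,\Omega.$$

The contributions of Steps 3 and 4 are $o(1/k)\Omega$. Together with (6), this proves the lemma. ∎

### 5.3 Verifying (E1)–(E3)

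Start from the clean term (1) and apply rounds repeatedly. Discard terms without pins, since they are zero. Stop a term permanently as soon as one of the following occurs:

- **(S1)** it has a pin within distance 1 of $A$;
- **(S2)** it has more than $m$ pins;
- **(S3)** it has made $k^3$ splits in the current round;
- **(S4)** it has completed $k^4$ rounds.

Every new pin is adjacent to a pin of the parent term. So no variable of $A$ is ever pinned or flipped. Supports have size at most $m+kd$, and each branch involves $O(k^4m^2)$ deletions and factors. The number of terms and moves is bounded in terms of $k$. Thus (E1) holds with $s=2^k$.

The expansion does not depend on $\omega$, so we may apply Lemma 6 with two different choices.

First take $\omega\equiv1$, which is admissible because $epkd\le1-\varepsilon$. The initial potential is at most 1. By Lemma 6, the terms stopped by (S2), (S3) and (S4) have total weights at most
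$$e^{-k^3},\qquad k^4\,2^{-k^{5/2}/10},\qquad e^{-\varepsilon k^3/2},$$
respectively. Twice their sum is at most $\zeta:=2^{-k^{12/5}}$.

Next, for $y\in V$, define
$$\omega_y(v)=\sum_{\ell\ge0}\Big(\frac{ep}{1-\varepsilon/2}\Big)^\ell\,\#\{\text{walks of length }\ell\text{ from }y\text{ to }v\}.$$
This function is admissible, and $\omega_y(y)\ge1$. With $\gamma=(1-\varepsilon)/(1-\varepsilon/2)<1$, it satisfies
$$\sum_{v:\operatorname{dist}(v,y)\ge r}\omega_y(v)\le\frac{\gamma^r}{1-\gamma}.$$

Take $\omega=\sum_{v\in A}\sum_{y:\operatorname{dist}(y,v)\le1}\omega_y$. A term stopped by (S1) has weight at most its potential. The initial potential is at most $\omega(b)$. By Lemma 6, (E2) therefore holds with
$$M(b,v)=2\sum_{y:\operatorname{dist}(y,v)\le1}\omega_y(b).$$
There are at most $kd$ choices of $y$, and each variable lies in at most $d$ clauses. So we may take $\eta=2kd^2\gamma^{R-1}/(1-\gamma)$.

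Finally, take $R=\lceil k^{6/5}\rceil$. Then $s^2\eta\to0$. Also $B=2^{O(k^{11/5})}$, so $s^2\zeta B\to0$. Thus (E3) holds for large $k$, and Theorem 4 proves Theorem 1(a). ∎

## 6. Proof of Theorem 1(b)

Above the local lemma bound, a tree can force a variable to be true in almost all solutions. Gebauer, Szabó and Tardos [GST] used trees in a related way for the satisfiability threshold.

Let $d=\lceil(1+\varepsilon)2^k/(ek)\rceil$. The gadget $T_0$ is a single variable, its root. The gadget $T_{h+1}$ has a new root $r$ and $d-1$ new clauses
$$r\vee\neg r_1\vee\dots\vee\neg r_{k-1},$$
where every $r_i$ in every clause is the root of a fresh copy of $T_h$. These formulas are linear and have degree at most $d$. The root has degree at most $d-1$.

Let $\rho_h$ be the number of solutions of $T_h$ with false root, divided by the number with true root. Then $\rho_0=1$ and $\rho_{h+1}=\varphi(\rho_h)$, where
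$$\varphi(\rho)=\big(1-(1+\rho)^{1-k}\big)^{d-1}.$$

We show that $\varphi(\rho)<\rho$ on $(0,1]$ for large $k$. Write $\rho=e^{-y}$ and $Y=(d-1)(1+\rho)^{1-k}$. Since $\varphi(\rho)\le e^{-Y}$, it suffices in the first two ranges to show $Y>y$.

- **$0\le y\le\varepsilon$.** We have $2/(1+\rho)=e^{y/2}/\cosh(y/2)\ge e^{(1-\varepsilon/4)y/2}$. Using $e^w\ge ew$, we get $Y\ge(d-1)2^{-k}e(k-1)(1-\varepsilon/4)\,y$. The coefficient of $y$ exceeds 1, and $Y>0$. So $Y>y$.
- **$\varepsilon\le y\le k$.** Here $Y\ge(d-1)2^{1-k}\big(2/(1+e^{-\varepsilon})\big)^{k-1}>k\ge y$.
- **$y\ge k$.** Here $\varphi(\rho)\le(k\rho)^3\le\rho^2$.

By continuity, $\rho_h$ decreases to 0. Eventually $\rho_{h+1}\le\rho_h^2$. So for any $N$, some $h=O(\log N)$ gives $k\rho_h\le4^{-N}$. This gadget has size $\mathrm{poly}(N)$, and its solutions can be counted exactly by recursion.

Now take a 3-SAT instance. As in [T], replace each variable by a cycle of implications on at least three copies, using a different copy for each occurrence. The resulting formula $\psi$ is equisatisfiable and linear, and has degree at most 3. Let $N$ be its number of variables.

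Pad every clause of $\psi$ to width $k$ with the negated roots of fresh copies of $T_h$. This gives a linear $k$-CNF formula $F$ of degree at most $d$. Let $Z_0$ be the product of the solution counts of its gadgets.

Each assignment satisfying $\psi$ has exactly $Z_0$ extensions to solutions of $F$. Every other assignment has at most $k\rho_hZ_0$ extensions. Therefore
$$Z(\psi)\le Z(F)/Z_0\le Z(\psi)+2^{-N}.$$
So a constant-factor approximation to $Z(F)$ decides whether $\psi$ is satisfiable.

If $\psi$ is satisfiable, a uniform solution of $F$ satisfies $\psi$ with probability at least $1-2^{-N}$. A polynomial-time sampler with error $1/3$ would therefore give NP = RP. ∎

Every formula in this reduction is satisfied by setting all gadget variables to false. Finding a solution is thus trivial on these instances, while counting and sampling are hard.

## References

- [A] D. Achlioptas. A sampling Lovász Local Lemma. arXiv:2609.18712.
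- [B] J. Beck. An algorithmic approach to the Lovász local lemma I. *Random Struct. Algorithms*, 1991.
- [BGGGS] I. Bezáková, A. Galanis, L. A. Goldberg, H. Guo, D. Štefankovič. Approximation via correlation decay when strong spatial mixing fails. *SIAM J. Comput.*, 2019.
- [CLWYY] Z. Chen, A. Lonkar, C. Wang, K. Yang, Y. Yin. Counting random $k$-SAT near the satisfiability threshold. arXiv:2411.02980.
- [EL] P. Erdős, L. Lovász. Problems and results on 3-chromatic hypergraphs and some related questions. *Infinite and Finite Sets*, 1975.
- [FA] A. Frieze, M. Anastos. Randomly coloring simple hypergraphs with fewer colors. *Inform. Process. Lett.*, 2017.
- [FGW] W. Feng, H. Guo, J. Wang. Improved bounds for randomly colouring simple hypergraphs. arXiv:2202.05554.
- [GGW] A. Galanis, H. Guo, J. Wang. Inapproximability of counting hypergraph colourings. *ACM Trans. Comput. Theory*, 2022.
- [GST] H. Gebauer, T. Szabó, G. Tardos. The local lemma is asymptotically tight for SAT. *J. ACM*, 2016.
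- [HSS] B. Haeupler, B. Saha, A. Srinivasan. New constructive aspects of the Lovász local lemma. *J. ACM*, 2011.
- [HSZ] J. Hermon, A. Sly, Y. Zhang. Rapid mixing of hypergraph independent sets. *Random Struct. Algorithms*, 2019.
- [HWY] K. He, C. Wang, Y. Yin. Deterministic counting Lovász local lemma beyond linear programming. *SODA*, 2023.
- [JMP] V. Jain, C. Mizgerd, H. T. Pham. A general counting and sampling Lovász local lemma. arXiv:2609.23671.
- [JPV] V. Jain, H. T. Pham, T. D. Vuong. Towards the sampling Lovász Local Lemma. arXiv:2011.12196.
- [LWYZZ] H. Liu, C. Wang, Y. Yin, Y. Zhang, C. Zhou. A counting and sampling Lovász Local Lemma. arXiv:2608.08616.
- [M] A. Moitra. Approximate counting, the Lovász local lemma, and inference in graphical models. *J. ACM*, 2019.
- [MT] R. Moser, G. Tardos. A constructive proof of the general Lovász local lemma. *J. ACM*, 2010.
- [QW] G. Qiu, J. Wang. Inapproximability of counting independent sets in linear hypergraphs. arXiv:2212.03072.
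- [T] C. Tovey. A simplified NP-complete satisfiability problem. *Discrete Appl. Math.*, 1984.
- [WY] C. Wang, Y. Yin. A sampling Lovász local lemma for large domain sizes. arXiv:2307.14872.
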